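\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\la}{\lambda}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\e}{\varepsilon}
\numberwithin{equation}{section}
\allowdisplaybreaks
\begin{document}
\title[Blow-up under strong logistic damping]{Finite-time blow-up under strong damping for the Cauchy problem to the parabolic-parabolic Keller-Segel system with logistic growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We ask how large $\mu$ must be to prevent blow-up in the Keller-Segel system
\begin{equation*}
\left.\aligned
\partial_tn-\Delta n&=-\chi\nabla\cdot(n\nabla c)+\la n-\mu n^2\\
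\tau\partial_tc-\Delta c&=-c+n
\endaligned\right\}\quad\text{in }\RR^d\times\RR^+,
\end{equation*}
where $\tau,\chi,\mu>0$ and $\la\ge0$. For $\tau=0$ the condition $\mu>\chi$ suffices in every dimension, whereas the known sufficient conditions for $\tau>0$, such as Winkler's $\mu>d\chi/4$, depend on $d$. We prove that the parabolic-elliptic threshold fails for every $\tau>0$. If $\mu>\chi$ and $(1-\tau)\mu<\chi$, then in all sufficiently high dimensions there are smooth, nonnegative, compactly supported data whose solutions blow up in finite time, in an asymptotically self-similar way. In particular, for $\tau\ge1$ no damping coefficient prevents blow-up in all dimensions. For $\tau=1$ we determine the order of the critical damping: it is $\chi\sqrt d$.
\end{abstract}
\maketitle

\section{Introduction}

\emph{Chemotaxis} is the motion of cells along the gradient of a chemical signal. When the cells emit the signal themselves, they attract each other and may aggregate. The model of Keller and Segel \cite{KS70}, supplemented by logistic birth and death, reads
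\begin{equation}\label{KS}
\left.\aligned
\partial_tn-\Delta n&=-\chi\nabla\cdot(n\nabla c)+\la n-\mu n^2\\
\tau\partial_tc-\Delta c&=-c+n
\endaligned\right\}.
\end{equation}
Here $n$ is the cell density, $c$ is the signal concentration, $\chi>0$ is the sensitivity and $\tau$ is the relaxation time of the signal. Without the logistic term, solutions can blow up in finite time when $d\ge3$ \cite{Win13}. A central question about \eqref{KS} is how strong the damping $-\mu n^2$ has to be in order to exclude such a collapse.

For the parabolic-elliptic system, $\tau=0$, the answer is essentially known. Solutions in bounded domains are global if $\mu\ge\frac{d-2}{d}\chi$ and $d\geq 3$ \cite{KaS16,TW07}. In $\RR^d$, bounded data give bounded solutions if $\mu>\chi$ \cite{SS17}. For closely related parabolic-elliptic models, Fuest \cite{Fu21} obtained blow-up when $d\ge5$ and $\mu<\frac{d-4}{d}\chi$, and Liu, Wang and Zhou \cite{LWZ25} reached the optimal range $\mu<\chi/3$ when $d=3$. Thus the critical damping never exceeds $\chi$. The reason is the maximum principle: for $\tau=0$ one has $-\chi n\Delta c-\mu n^2\le(\chi-\mu)n^2$.

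Much less is known for $\tau>0$. In the plane any $\mu>0$ suffices \cite{OT02}. In higher dimensions, Winkler \cite{Win10} proved boundedness in bounded convex domains for large $\mu$, and observed that
\begin{equation}\label{Wcond}
\mu>\frac{d\chi}{4}
\end{equation}
is enough when $\tau=1$. Nie and Zheng \cite{NZ22} proved boundedness in $\RR^d$ for all $\tau>0$ and large $\mu$; see also \cite{HSZ23}. Further sufficient conditions were given in \cite{Xiang18,ZLBZ18}. The one in \cite{ZLBZ18} is the parabolic-elliptic threshold multiplied by a maximal regularity constant. Recently Jiang \cite{Ji26} showed that \eqref{Wcond} suffices in bounded convex domains for every $\tau>0$. Below these thresholds, global weak solutions exist \cite{La15} and large transient densities can appear \cite{Win17}. Whether blow-up occurs there was posed as an open problem in \cite{NZ22}, and the question is recorded again in \cite{TZK26}.

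These results leave open whether the growth of \eqref{Wcond} with $d$ belongs to the equation or only to the proofs. The purpose of this paper is to decide this. We consider \eqref{KS} in $\RR^d$, with $\la\ge0$ and initial data
\begin{equation}\label{ini}
0\le n(\cdot,0)=n_0\in L^\infty(\RR^d),\qquad 0\le c(\cdot,0)=c_0\in W^{1,\infty}(\RR^d).
\end{equation}
Our main result produces blow-up in a range of $\mu$ in which the parabolic-elliptic system has only bounded solutions.

\begin{theorem}\label{thm-blow}
Let $\chi,\tau>0$ and $\la\ge0$, and assume that
\begin{equation}\label{range}
\mu>\chi\qquad\text{and}\qquad(1-\tau)\mu<\chi.
\end{equation}
Then there is $d_0=d_0(\tau,\mu/\chi)$ such that, for every $d\ge d_0$, there exist $T_0>0$ and a smooth positive radial function $N$ on $\RR^d$, vanishing at infinity, with the following property. For each $T\in(0,T_0]$ there are nonnegative radial data $n_0,c_0\in C_c^\infty(\RR^d)$ for which the classical solution of \eqref{KS} blows up at time $T$, and
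\begin{equation}\label{conv}
\lim_{t\nearrow T}\big\|\chi(T-t)\,n\big(\sqrt{T-t}\,\cdot\,,t\big)-N\big\|_{L^\infty(\RR^d)}=0.
\end{equation}
If $\tau=1$, one can take $d_0=C_0(\mu/\chi)^2$ with an absolute constant $C_0$.
\end{theorem}

The second condition in \eqref{range} is void for $\tau\ge1$. The last assertion of the theorem is optimal up to the value of $C_0$, as the following complement shows.

\begin{theorem}\label{thm-bound}
Let $\tau=1$, $\chi>0$, $\la\ge0$ and $d\ge4$. If $\mu>(\sqrt d-1)\chi$, then every solution of \eqref{KS}, \eqref{ini} is global, and
\[\sup_{t>0}\big(\|n(t)\|_{L^\infty(\RR^d)}+\|c(t)\|_{W^{1,\infty}(\RR^d)}\big)<\infty.\]
\end{theorem}

For fixed $\chi$ and $\la$, define the \emph{critical damping} $\mu_*(d,\tau)$ as the infimum of all $\mu_0>0$ such that, for every $\mu>\mu_0$, all solutions of \eqref{KS}, \eqref{ini} are global and bounded. The theorem of \cite{NZ22} says that $\mu_*(d,\tau)<\infty$. The two theorems above immediately give the following.

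\begin{corollary}\label{cor}
For all sufficiently large $d$,
\[C_0^{-1/2}\sqrt d\,\chi\le\mu_*(d,1)\le(\sqrt d-1)\chi.\]
Moreover,
\[\lim_{d\to\infty}\mu_*(d,\tau)=\infty\quad\text{if }\tau>1,\qquad
\liminf_{d\to\infty}\mu_*(d,\tau)\ge\frac{\chi}{1-\tau}\quad\text{if }0<\tau<1.\]
\end{corollary}

\begin{remark}
The blow-up in Theorem \ref{thm-blow} is of type I. By equation \eqref{profile} below, $N$ has a strict local minimum at the origin. The density is therefore largest near a collapsing sphere.
\end{remark}

\begin{remark}
We do not compute $d_0$, and Theorem \ref{thm-blow} gives no information in a prescribed low dimension such as $d=3$. We also leave open the growth rate of $\mu_*(d,\tau)$ for $\tau>1$, and whether $\mu_*(d,\tau)\to\chi/(1-\tau)$ for $\tau<1$.
\end{remark}

We now describe the ideas, taking $\chi=1$. A formal computation, which is not used in the proofs, explains \eqref{range}. For radial functions of $\xi=|x|^2/(2d)$ one has $\Delta=\partial_\xi+\frac{2\xi}{d}\partial_\xi^2$. Dropping the linear zero-order terms and letting $d\to\infty$, we find for $q=-\partial_\xi c$ the relaxation system
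\[\partial_tn-\partial_\xi n=n(q-\mu n),\qquad\tau\partial_tq-\partial_\xi q=-\partial_\xi n.\]
Its characteristics travel towards the origin with speeds $1$ and $1/\tau$. The equilibrium $n=q/\mu$ travels with speed $(1-1/\mu)/\tau$. Condition \eqref{range} says exactly that this speed is positive and smaller than both characteristic speeds. Hence the subcharacteristic stability condition \cite{Liu87} is violated, and one may hope for an inward-moving wave that sustains itself.

We construct such a wave as a backward self-similar solution, without using any approximate profile. Following a classical device for superlinear elliptic problems \cite{FLN82}, we add a source of strength $a\ge0$ to the profile equation and use the Leray-Schauder degree. The new ingredient is a \emph{gap estimate}, Proposition \ref{prop-gap}. We introduce a seminorm $\Phi$ which measures the signal near and outside the sphere where the Gaussian weights of the problem concentrate. In high dimension, no positive solution has $\frac12<\Phi\le1$, whatever the value of $a$. This is where $(1-\tau)\mu<1$ enters. The condition $\mu>1$ yields a priori bounds in the set $\{\Phi\le1\}$. It follows that the degree in this set is zero. Since the trivial solution has index one, there is another solution. Finally, the terms $\la n$ and $-c$ are restored, and the data are localized, by a finite-codimensional stability argument in the spirit of \cite{CRS19,CZ24,GS24,LZ24}.

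The paper is arranged as follows. Section 2 contains the local theory. In Section 3 we construct the profiles. Theorems \ref{thm-blow} and \ref{thm-bound} are proved in Section 4.

\medskip
\noindent\textbf{Notation.} We write $\|\cdot\|_\infty$ for the supremum norm, $f_+=\max\{f,0\}$, and $C_0(\RR^d)$ for the continuous functions vanishing at infinity. The letters $C$ and $\gamma$ denote large and small positive constants which may vary between occurrences, and $f\asymp g$ means $\gamma g\le f\le Cg$. Radial functions are identified with functions of $r=|x|$. Replacing $(n,c,\mu)$ by $(\chi n,\chi c,\mu/\chi)$, \emph{we assume from now on that $\chi=1$.}

\section{Local-in-time theory for the Cauchy problem}

We begin with the standard local existence statement; compare \cite[Section 2]{NZ22}.

\begin{proposition}\label{prop-local}
For data satisfying \eqref{ini}, system \eqref{KS} has a unique maximal mild solution $(n,c)\in L^\infty_{\rm loc}([0,T_{\max});L^\infty\times W^{1,\infty})$. It is nonnegative, and it is smooth with bounded derivatives on $\RR^d\times[t_1,t_2]$ whenever $0<t_1<t_2<T_{\max}$. If $T_{\max}<\infty$, then $n$ is unbounded on $\RR^d\times(0,T_{\max})$.
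\end{proposition}

\begin{proof}
Since $\|\nabla e^{t\Delta}g\|_\infty\le Ct^{-1/2}\|g\|_\infty$, the equations
\begin{align*}
n(t)&=e^{t\Delta}n_0+\int_0^te^{(t-s)\Delta}\big(-\nabla\cdot(n\nabla c)+\la n-\mu n^2\big)\dd s,\\
c(t)&=e^{\frac t\tau(\Delta-1)}c_0+\frac1\tau\int_0^te^{\frac{t-s}{\tau}(\Delta-1)}n\dd s
\end{align*}
are uniquely solvable by contraction, for a time depending only on the norm of the data in $L^\infty\times W^{1,\infty}$. Parabolic regularity gives smoothness, and the maximum principle gives nonnegativity. By the second equation, a bound for $n$ implies a bound for $c$ in $W^{1,\infty}$. This proves the last assertion.
\end{proof}

For $\e>0$, the rescaled functions $\e n(\sqrt\e x,\e t)$ and $\sqrt\e\,(\nabla c)(\sqrt\e x,\e t)$, which we call $n$ and $w$, satisfy
\begin{equation}\label{KSe}
\left.\aligned
\partial_tn-\Delta n&=-\nabla\cdot(nw)+\e\la n-\mu n^2\\
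\tau\partial_tw-\Delta w&=\nabla n-\e w
\endaligned\right\}.
\end{equation}
We study mild solutions of \eqref{KSe}, for $\e$ near $0$, in the Banach space $X$ of pairs $z=(n,w)\in C_0(\RR^d)\times C_0(\RR^d)^d$ such that $n$ is a radial function and $w$ is a radial vector field. Let $U_0(t)$ be the solution operator on $X$ of the free system $\partial_tn=\Delta n$, $\tau\partial_tw=\Delta w+\nabla n$.

\begin{lemma}\label{lem-flow}
Let $\bar z=(\bar n,\bar w)\in C([0,t_0];X)$ solve \eqref{KSe} with $\e=0$. For $(z_0,\e)$ near $(\bar z(0),0)$, the solution $z$ of \eqref{KSe} with $z(0)=z_0$ exists on $[0,t_0]$, and $(z_0,\e)\mapsto z\in C([0,t_0];X)$ is smooth. The derivative of $z_0\mapsto z(t_0)$ at $(\bar z(0),0)$ differs from $U_0(t_0)$ by a compact operator.
\end{lemma}

\begin{proof}
The Duhamel terms of \eqref{KSe} are continuous polynomial maps of $(z,\e)\in C([0,t_0];X)\times\RR$. Their derivative in $z$ is a Volterra operator with kernel bounded by $C(t-s)^{-1/2}$, so its spectral radius is zero. The first assertion follows from the implicit function theorem.

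Let $(n,w)$ solve the linearized system with $\|z_0\|_X\le1$. The difference $(n^1,w^1)=(n,w)-U_0(t)z_0$ satisfies
\[n^1(t)=-\int_0^te^{(t-s)\Delta}\big(\nabla\cdot(n\bar w+\bar nw)+2\mu\bar nn\big)\dd s,\qquad
w^1(t)=\frac1\tau\int_0^t\nabla e^{\frac{t-s}\tau\Delta}n^1\dd s.\]
The functions $|n\bar w+\bar nw|$ and $|\bar nn|$ are dominated by one element of $C_0(\RR^d)$, independent of $z_0$ and $t$. Convolution with an integrable kernel preserves $C_0(\RR^d)$, so the same is true of $n^1$, and then of $w^1$. Moreover, $n^1(t_0)$ and $w^1(t_0)$ are bounded in $C^{1/2}(\RR^d)$, because $\|\nabla e^{s\Delta}g\|_{C^{1/2}}\le Cs^{-3/4}\|g\|_\infty$ for bounded $s$. The Arzel\`a-Ascoli theorem gives compactness.
\end{proof}

\section{Construction of self-similar profiles}

Throughout this section,
\[\mu>1,\qquad\kappa:=1-\mu(1-\tau)_+>0.\]
We look for a solution of \eqref{KSe} with $\e=0$ of the form
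\begin{equation}\label{ansatz}
\bar n=\frac1{1-t}N\Big(\frac{|x|}{\sqrt{1-t}}\Big),\qquad
\bar w=-\frac1{\sqrt{1-t}}W\Big(\frac{|x|}{\sqrt{1-t}}\Big)\frac x{|x|}.
\end{equation}
Set
\[b(r)=\frac{d-1}r-\frac r2,\qquad\sigma(r)=\frac{d-1}r-\frac{\tau r}2,\qquad\rho(r)=r^{d-1}e^{-\tau r^2/4}.\]
The decreasing functions $b$ and $\sigma$ vanish at $r_b=\sqrt{2(d-1)}$ and $r_\sigma=\sqrt{2(d-1)/\tau}$ respectively. Since $\rho'/\rho=\sigma$ and $\sigma'\le-\tau/2$, the function
\[\omega(r):=\frac1{\rho(r)}\int_0^r\rho\quad(r\le r_\sigma),\qquad\omega(r):=\frac1{\rho(r)}\int_r^\infty\rho\quad(r>r_\sigma)\]
satisfies
\begin{equation}\label{omega}
\omega\le\min\big\{|\sigma|^{-1},\sqrt{\pi/\tau}\big\}.
\end{equation}
To a bounded continuous function $N$ on $[0,\infty)$ we associate
\begin{equation}\label{AW}
A=\frac{\int_0^\infty N\rho}{\int_0^\infty\rho},\qquad
W(r)=\frac1{\rho(r)}\int_0^r(N-A)\rho=-\frac1{\rho(r)}\int_r^\infty(N-A)\rho,
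\end{equation}
and
\begin{equation}\label{h}
h=\frac{\tau r}2W-(\mu-1)N-1-A.
\end{equation}
Then $W'+\sigma W=N-A$, and \eqref{omega} gives
\begin{equation}\label{Wlin}
|W(r)|\le2\omega(r)\|N\|_\infty\le C(d,\tau)\frac r{1+r^2}\|N\|_\infty.
\end{equation}
The function $V(x)=-\int_0^{|x|}W$ solves
\begin{equation}\label{V}
\Delta V-\frac\tau2x\cdot\nabla V=A-N.
\end{equation}
Hence $\bar c=-\frac A\tau\log(1-t)+V(x/\sqrt{1-t})$ solves $\tau\partial_t\bar c=\Delta\bar c+\bar n$, and $\bar w=\nabla\bar c$ satisfies the second equation of \eqref{KSe}. Using $W'+\frac{d-1}rW=N-A+\frac{\tau r}2W$, we see that the first equation of \eqref{KSe} becomes
\begin{equation}\label{profile}
N''+(b+W)N'+hN=0,\qquad N'(0)=0.
\end{equation}

Our large parameter is $K$, defined by
\[R=\min\{r_b,r_\sigma\},\qquad K=\sqrt{R/\mu}.\]

\begin{theorem}[Existence of profiles]\label{thm-profile}
There is $K_0=K_0(\tau,\mu)$, which is an absolute constant if $\tau=1$, such that for $K\ge K_0$ problem \eqref{profile} has a positive solution $N\in C_0(\RR^d)$. The functions $N$ and $V$ are smooth on $\RR^d$, and $\tau rW(r)\to2A>0$ as $r\to\infty$.
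\end{theorem}

To prove this, we fix $0\le f\in C_c^\infty((1,2))$ with $f\not\equiv0$. For $a\ge0$ and $Y>r_b+r_\sigma$ we consider the approximate problem
\begin{equation}\label{approx}
N''+(b+W)N'+hN+af=0\quad\text{in }(0,Y),\qquad N'(0)=N(Y)=0.
\end{equation}
Here $N$ is extended by zero to $r>Y$, and $A$, $W$, $h$ are given by \eqref{AW} and \eqref{h}. We define
\[\Phi(N)=\max\bigg\{R|A|,\ \sup_{r\ge R-K}\frac{\tau r|W(r)|}{1+b_+(r)^2/4}\bigg\}.\]
By \eqref{Wlin}, this seminorm is continuous with respect to $\|\cdot\|_\infty$. The following proposition is the key estimate of the paper.

\begin{proposition}[Gap estimate]\label{prop-gap}
There is $K_0=K_0(\tau,\mu)$, which is an absolute constant if $\tau=1$, with the following property. Let $K\ge K_0$, $a\ge0$ and $Y>r_b+r_\sigma$, and let $N$ be a solution of \eqref{approx} which is positive on $[0,Y)$. If $\Phi(N)\le1$, then $\Phi(N)\le\frac12$.
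\end{proposition}

\begin{proof}
In this proof, constants depend only on $(\tau,\mu)$ if $\tau\ne1$, and are absolute if $\tau=1$. The symbol $o(\cdot)$ refers to $K\to\infty$, with the same uniformity, and $K$ is always assumed to be large. Recall that $R=\mu K^2$. Put
\[B=\begin{cases}K,&\tau\le1,\\R,&\tau>1,\end{cases}\qquad
S=\begin{cases}R,&\tau<1,\\K,&\tau\ge1,\end{cases}\qquad M=\frac{SB^2}R.\]
On the interval $I=[R-7K,R-K/4]$ we have
\[r=(1+o(1))R,\qquad b\asymp B,\qquad\sigma\asymp S,\qquad|b'|+|\sigma'|\le C.\]
If $\tau\ge1$, then $\mu\sigma\le C\mu K=o(R)$ on $I$. If $\tau<1$, then $\mu\sigma=\mu(1-\tau)r/2+\mu b$ with $\mu b=o(R)$. In all cases,
\begin{equation}\label{gain}
\mu\sigma\le\frac R2,\qquad\frac{\tau r}2-(\mu-1)\sigma=b+\frac r2-\mu\sigma\ge b+\frac{\kappa R}3\qquad\text{on }I.
\end{equation}
For $r\le r_\sigma$ we split $W=\Omega-A\omega$, where
\[\Omega(r)=\frac1{\rho(r)}\int_0^rN\rho>0,\qquad\Omega'+\sigma\Omega=N.\]
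Since $0<A\le1/R$, on $I$ we have $0\le A\omega\le C/(RS)$ and $0\le\omega'=1-\sigma\omega\le1$. Thus $\tilde b:=b-A\omega$ satisfies
\begin{equation}\label{btilde}
\begin{gathered}
b+W=\tilde b+\Omega,\qquad\gamma B\le\tilde b\le b,\qquad|\tilde b'|\le C,\\
h\ge\frac{\tau r}2\Omega-(\mu-1)N-2\qquad\text{on }I.
\end{gathered}
\end{equation}
We shall follow the solution towards the origin, so a dot denotes $-\mathrm d/\mathrm dr$. On $(2,Y)$ the source $f$ vanishes, and $p=\dot N/N$ solves the Riccati equation
\begin{equation}\label{Ric}
\dot p=-p^2+(b+W)p-h.
\end{equation}

\medskip
\noindent\textbf{Step 1: Monotonicity in the outer region.} We claim that
\begin{equation}\label{plow}
p>\frac{b_+}4\qquad\text{on }[R-K,Y).
\end{equation}
On this interval, $\Phi(N)\le1$ and \eqref{h} give $h\le-\frac12+\frac18b_+^2$. In particular $N''>0$ at every critical point of $N$ in $[r_b,Y)$. Since $N'(Y)<0$ by uniqueness for linear ordinary differential equations, it follows that $N'<0$ on $[r_b,Y]$.

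On $[R-K,r_b]$ we have $0\le b\le\tau r/2$. Indeed, $b\le CK$ if $\tau<1$, while $b=\sigma+(\tau-1)r/2$ and $\sigma\le CK$ if $\tau\ge1$. Consequently $|W|b/4\le\frac18+\frac1{32}b^2$. As $\dot b=1+b/r$, at any point of this interval where $p=b/4$ we obtain
\[\dot p-\frac{\dot b}4=\frac{3b^2}{16}+\frac{Wb}4-h-\frac14-\frac b{4r}\ge\frac{b^2}{32}+\frac18-\frac b{4r}>0.\]
So $p-b/4$, which is positive at $r_b$, cannot vanish as $r$ decreases to $R-K$. This proves \eqref{plow}.

The bound $\Phi(N)\le1$ also gives
\begin{equation}\label{Om0}
\Omega\le\frac{1+b^2/4}{\tau r}+\frac C{RS}\le\min\Big\{b,\frac{CM}S\Big\}\qquad\text{on }[R-K,R-K/4].
\end{equation}
Integrating $N=\Omega'+\sigma\Omega$ over $[r-1/S,r]$, and using that $N$ decreases, we find a constant $C_1$ such that
\begin{equation}\label{N0}
N\le C_1M\qquad\text{on }[R-K+1,R-K/4].
\end{equation}

\medskip
\noindent\textbf{Step 2: A lower bound for $\Omega$ in terms of $N$.} We first show that
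\begin{equation}\label{pneg}
p\ge-\frac{C(1+\mu N)}B\qquad\text{on }[R-6K,R-K/4].
\end{equation}
Let $v=-p$. By \eqref{btilde} and \eqref{Ric}, there is $\gamma_1>0$ such that, at points of $I$ where $v\ge0$,
\[\dot v\ge v^2+2\gamma_1Bv-2(1+\mu N).\]
Suppose that $\gamma_1Bv\ge2(1+\mu N)$ at some $r_0\in[R-6K,R-K/4]$. As $r$ decreases from $r_0$, $N$ decreases and $v$ increases, so this inequality persists. Hence $\dot v\ge v^2+\gamma_1Bv$, with $v(r_0)\ge2/(\gamma_1B)$. Then $v$ becomes infinite within a distance $CB^{-1}\log B<1$, which contradicts the positivity of $N$. This proves \eqref{pneg}.

By \eqref{pneg}, the function $u=1/N$ satisfies $\dot u\le C(u+\mu)/B$. For $r\in[R-5K,R-K/4]$ and $0\le x\le1$, it follows that
\[N(r-x)\ge\frac{e^{-C/B}N(r)}{1+C\mu N(r)x/B}.\]
Furthermore $\rho(r-x)\ge\rho(r)e^{-\sigma(r-1)x}$ and $\sigma(r-1)=(1+o(1))\sigma(r)$. We insert these bounds in the definition of $\Omega$ and substitute $s=\sigma(r-1)x$. Since $M/(BS)=B/R$, this yields
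\begin{equation}\label{Omlow}
\sigma\Omega\ge(1-o(1))\,N\int_0^{\gamma S}\frac{e^{-s}\dd s}{1+C\frac{\mu B}R\frac NMs}\qquad\text{on }[R-5K,R-K/4].
\end{equation}
Note that $\mu B/R=1/K$ if $\tau\le1$, and $\mu B/R=\mu$ if $\tau>1$.

We draw two consequences. First, keeping only $0\le s\le1$ in \eqref{Omlow}, we get
\begin{equation}\label{Omlog}
R\Omega\ge\gamma B^2\log(1+N/M)\qquad\text{on }[R-5K,R-K/4].
\end{equation}
Second, let $\Lambda$ be fixed, and let $K$ be large depending on $\Lambda$. At points of this interval where $N\le\Lambda M$, \eqref{Omlow} gives
\begin{equation}\label{NOm}
N\le(1+o(1))\sigma\Omega\quad\text{if }\tau\le1,\qquad N\le C(\Lambda)\sigma\Omega\quad\text{if }\tau>1.
\end{equation}
Recall that $\mu\sigma\le R/2$ always, and that $\mu\sigma=o(R)$ if $\tau>1$. In both cases we therefore have $(\mu-1)N\le((\mu-1)\sigma+o(R))\Omega$. By \eqref{gain} and \eqref{btilde}, at these points
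\begin{equation}\label{hlow}
h\ge\Big(b+\frac{\kappa R}4\Big)\Omega-2.
\end{equation}

\medskip
\noindent\textbf{Step 3: Extending the bound for $N$ inwards.} Let $\Lambda>C_1$, to be chosen below. Let $J=[r_-,R-K/4]$ be the largest interval of this form in $[R-5K,R-K/4]$ on which $N\le\Lambda M$. By \eqref{N0}, $r_-\le R-K+1$. From \eqref{Ric} and \eqref{hlow},
\begin{equation}\label{Ric1}
\dot p\le-p(p-\tilde b)+\Big(p-b-\frac{\kappa R}4\Big)\Omega+2\qquad\text{on }J.
\end{equation}
Put $\zeta=p-b$. Since $\dot b>0$ and $\tilde b\le b$, at points of $J$ where $\zeta\ge0$ we have
\[\dot\zeta\le-p\zeta+\Big(\zeta-\frac{\kappa R}4\Big)\Omega+2.\]
On $[R-K/2,R-K/4]$ we know from \eqref{Om0} that $\Omega\le b$. There $\dot\zeta\le2-\zeta^2$ whenever $\zeta\ge0$, and hence $\zeta(R-K/3)<2$. Moreover, $\dot\zeta<0$ at any point of $J$ where $\zeta=2$. Thus, on $J'=[r_-,R-K/3]$,
\begin{equation}\label{Ric2}
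p\le b+2,\qquad\dot p\le-p^2+\tilde bp-\frac{\kappa R}5\Omega+2.
\end{equation}
It follows that there is $C_2$, independent of $\Lambda$, such that
\begin{equation}\label{Sturm}
\min_QR\Omega\le C_2B^2\qquad\text{for every interval }Q\subset J'\text{ of length }1/B.
\end{equation}
Indeed, if this failed for a large $C_2$, then \eqref{Ric2} would give $\dot p\le-\frac12(p^2+100B^2)$ on $Q$. The function $\arctan(p/(10B))$ would then vary by at least $5>\pi$ on $Q$, which is impossible.

Suppose that $r_->R-5K$. Then $N(r_-)=\Lambda M$. Since $p\le CB$, we have $N\ge\gamma\Lambda M$ on $[r_-,r_-+1/B]$. Now \eqref{Omlog} and \eqref{Sturm} give $\gamma\log(1+\gamma\Lambda)\le C_2$, with constants independent of $\Lambda$. We fix $\Lambda$ so large that this is false. Then $J'=[R-5K,R-K/3]$. Since $\mu M/B=\mu SB/R\le CB$, estimates \eqref{pneg}, \eqref{NOm} and \eqref{Ric2} show that
\begin{equation}\label{Har}
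|p|\le CB,\qquad\Omega\ge\gamma N/S\qquad\text{on }J'.
\end{equation}

\medskip
\noindent\textbf{Step 4: Smallness on $[R-K,R-K/4]$.} By \eqref{Ric2} and \eqref{Har},
\[N''+\tilde bN'=N(\dot p+p^2-\tilde bp)\le2N-\gamma\frac RSN^2\qquad\text{on }J'.\]
So, despite the damping, $N$ is a supersolution of an equation with a focusing quadratic term, and the test function method \cite{MP01} applies. Take a cut-off function $0\le\psi\le1$ supported in the interior of $J'$, with $\psi=1$ on $[R-4K,R-K/2]$, $|\psi'|\le C/K$ and $|\psi''|\le C/K^2$. We multiply by $\psi^4$ and integrate by parts. Using $B\ge K$, we get
\[\frac RS\int N^2\psi^4\dd r\le\frac{CB}K\int N\psi^2\dd r\le\frac{CB}{\sqrt K}\Big(\int N^2\psi^4\dd r\Big)^{1/2}.\]
Hence $\int N^2\psi^4\dd r\le CM^2/(B^2K)$. By \eqref{Har}, the values of $N$ on an interval of length $1/B$ are comparable. Therefore $N^2\le CM^2/(BK)$ on $[R-4K,R-K/2]$. Together with Step 1, this gives
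\[N\le\frac{CM}K\qquad\text{on }[R-4K,\infty).\]
By \eqref{Sturm}, there is a point of $[R-3K,R-2K]$ at which $\Omega\le C_2M/S$. Integrating $\Omega'+\sigma\Omega=N$ from that point, we obtain
\[\Omega\le\frac{CM}S\Big(e^{-\gamma SK}+\frac1K\Big)\le\frac{CB^2}{RK}\qquad\text{on }[R-K,R-K/4].\]
Since $|W|\le\Omega+C/(RS)$ and $b\asymp B$, we conclude that
\begin{equation}\label{small1}
\frac{\tau r|W|}{1+b_+^2/4}\le\frac CK\qquad\text{on }[R-K,R-K/4].
\end{equation}

\medskip
\noindent\textbf{Step 5: Smallness on $[R-K/4,\infty)$.} Let $r_0=R-K/4$. By \eqref{plow}, $p\ge\gamma K$ on $[R-K,R-K/2]$. For $\delta=CMe^{-\gamma K^2}$, with suitable constants, we thus have
\[N\le\delta\quad\text{on }[R-K/2,\infty),\qquad\Omega(r_0)\le\delta.\]
The second bound follows by integrating the equation for $\Omega$ over $[R-K/2,r_0]$. As $\rho$ increases on $[r_0,r_0+1]$,
\[A\int_0^\infty\rho=\rho(r_0)\Omega(r_0)+\int_{r_0}^\infty N\rho\le2\delta\int_0^\infty\rho.\]
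For $r_0\le r\le r_\sigma$ we have $\Omega\le\delta+\delta\omega$, so $|W|\le C\delta$. For $r>r_\sigma$, the last formula in \eqref{AW} gives $|W|\le2\delta\omega$. By \eqref{omega},
\begin{equation}\label{small2}
RA+\sup_{r\ge r_0}\tau r|W|\le CR\delta\le CSB^2e^{-\gamma K^2}\le CK^5e^{-\gamma K^2}.
\end{equation}
In the last inequality we used that $S=B=K$ if $\tau=1$, and that constants may depend on $\mu$ otherwise. Estimates \eqref{small1} and \eqref{small2} show that $\Phi(N)\le C/K$, which completes the proof.
\end{proof}

From now on $d$, $\tau$ and $\mu$ are fixed with $K\ge K_0$. Constants may depend on them and on $f$, but not on $a$ or $Y$.

\begin{lemma}\label{lem-apriori}
There is $C_*$ such that every nonnegative solution of \eqref{approx} with $\Phi(N)\le1$ satisfies $\|N\|_\infty+a\le C_*$.
\end{lemma}

\begin{proof}
The bound on $A$ gives $\int_0^\infty N\rho\le C$, and hence $|W|\le Cr^{1-d}$ on $(0,R]$. For $r\ge R$ we have $r|W|\le C$, because $\Phi(N)\le1$. Using \eqref{Wlin} for small $r$, we obtain
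\[\frac{\tau r}2|W|\le\frac{\mu-1}2\|N\|_\infty+C\qquad\text{for all }r\ge0.\]
At a maximum point of $N$ in the ball $\{|x|<Y\}$ we have $hN+af\ge0$. By \eqref{h}, this gives $\frac{\mu-1}2\|N\|_\infty^2\le C\|N\|_\infty+Ca$. Thus $\|N\|_\infty\le C(1+\sqrt a)$.

Next we multiply \eqref{approx} by $f$ and integrate by parts. On $[1,2]$ we have $|W|\le C$ and $|W'|+|h|\le C(1+N)$, and $\int_1^2N\dd r\le C$. Therefore
\[a\int_1^2f^2\dd r\le C\int_1^2(N+N^2)\dd r\le C(1+\|N\|_\infty)\le C(1+\sqrt a).\]
The lemma follows.
\end{proof}

With these two estimates in hand, we can construct the profile.

\begin{proof}[Proof of Theorem \ref{thm-profile}]
\textbf{Step 1: Solutions in a ball.} Let $X_Y$ be the space of continuous radial functions on $\{|x|\le Y\}$ which vanish on the boundary. For $N\in X_Y$, define $W$ and $h$ by \eqref{AW} and \eqref{h}. Let $\mathcal T_a(N)$ be the solution $U$ of
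\[-\Delta U+\Big(\frac r2-W\Big)\partial_rU=hN_++af\quad\text{in }\{|x|<Y\},\qquad U=0\quad\text{on }\{|x|=Y\}.\]
By \eqref{Wlin} and the $W^{2,q}$ theory \cite[Chapter 9]{GT}, the map $(a,N)\mapsto\mathcal T_a(N)\in X_Y$ is continuous and compact. A fixed point is nonnegative, by the maximum principle on the set $\{N<0\}$. It is therefore a classical solution of \eqref{approx}. By the strong maximum principle, it is either zero or positive on $[0,Y)$.

Consider the bounded open set
\[\mathcal O=\{N\in X_Y:\ \Phi(N)<1,\ \|N\|_\infty<C_*+1\}.\]
By Proposition \ref{prop-gap} and Lemma \ref{lem-apriori}, $\mathcal T_a$ has no fixed point on $\partial\mathcal O$ for any $a\ge0$, and none in $\overline{\mathcal O}$ for $a>C_*$. Homotopy invariance gives
\[\deg(\mathrm{Id}-\mathcal T_0,\mathcal O,0)=0.\]
On the other hand, let $N=\vartheta\mathcal T_0(N)$ with $N\ne0$ and $0<\vartheta\le1$. As before $N\ge0$, and $h\ge0$ at a maximum point of $N$. At that point $\tau rW/2\ge1$. By \eqref{Wlin}, it follows that $\|N\|_\infty\ge\gamma_*$ for some $\gamma_*>0$ independent of $Y$. Hence the degree of $\mathrm{Id}-\mathcal T_0$ on a small ball around $0$ equals one. Consequently \eqref{approx} with $a=0$ has a positive solution $N_Y$ such that
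\[\Phi(N_Y)<1,\qquad\gamma_*\le\|N_Y\|_\infty\le C_*.\]

\medskip
\noindent\textbf{Step 2: The limit $Y\to\infty$.} For $r\ge r_b$, the coefficients associated with $N_Y$ satisfy $h\le-\frac12$ and $|W|\le1/(\tau r)$. Thus $g=r^{-1/2}$ satisfies
\[g''+(b+W)g'+hg\le\Big(-\frac14+\frac C{r^2}\Big)g<0\]
for $r\ge r_*$, with $r_*\ge r_b$ independent of $Y$. The maximum principle gives $N_Y\le C_*(r_*/r)^{1/2}$.

By interior elliptic estimates, a sequence $N_{Y_j}$ with $Y_j\to\infty$ converges uniformly on $\RR^d$, and in $C^1_{\rm loc}$, to some $N\in C_0(\RR^d)$ with $N\ge0$ and $\|N\|_\infty\ge\gamma_*$. By \eqref{Wlin}, the limit solves \eqref{profile}, and so it is positive. Elliptic regularity for \eqref{V} and \eqref{profile} shows that $N$ and $V$ are smooth. Finally, $N\to0$ and $\tau r\omega\to2$ at infinity, so \eqref{AW} gives $\tau rW\to2A$.
\end{proof}

\section{Proof of main results}

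\begin{proof}[Proof of Theorem \ref{thm-blow}]
For fixed $\tau$ and $\mu$ we have $K\to\infty$ as $d\to\infty$. For $\tau=1$ we have $K^4=2(d-1)/\mu^2$, so $K\ge K_0$ as soon as $d\ge C_0\mu^2$ with $C_0=\max\{2,K_0^4\}$. Thus Theorem \ref{thm-profile} applies in the stated range of dimensions. Let $Z=(N,\nabla V)\in X$, and let $\bar z=(\bar n,\bar w)$ be the solution \eqref{ansatz}, so that $\bar z(0)=Z$.

\medskip
\noindent\textbf{Step 1: Renormalization.} Define $D:X\to X$ by
\[D(n,w)(x)=\Big(\frac14n\Big(\frac x2\Big),\ \frac12w\Big(\frac x2\Big)\Big).\]
Put $\mathcal F(z_0,\e)=Dz(3/4)$, where $z$ solves \eqref{KSe} with $z(0)=z_0$. By Lemma \ref{lem-flow}, $\mathcal F$ is smooth near $(Z,0)$, and by \eqref{ansatz}, $\mathcal F(Z,0)=Z$. If $z$ solves \eqref{KSe} with parameter $\e$, then $t\mapsto Dz(\frac34+\frac t4)$ solves it with parameter $\e/4$. Hence the rescaled states $z_k=D^kz(1-4^{-k})$ obey
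\begin{equation}\label{iter}
z_{k+1}=\mathcal F(z_k,4^{-k}\e).
\end{equation}
Conversely, a sequence which satisfies \eqref{iter} and stays near $Z$ defines a solution on $[0,1)$.

Let $L$ be the derivative of $\mathcal F(\cdot,0)$ at $Z$. The operator $DU_0(3/4)$ is block triangular, with diagonal blocks of norm at most $\frac14$ and $\frac12$. Its spectral radius is therefore at most $\frac12$. By Lemma \ref{lem-flow}, $L$ is a compact perturbation of it. So the spectrum of $L$ outside the closed disc of radius $\frac12$ consists of isolated eigenvalues of finite algebraic multiplicity.

Choose $\theta\in(\frac12,1)$ such that $L$ has no spectrum on the circle of radius $\theta$. Let $P_s$ and $P_u$ be the spectral projections for the inside and the outside of this circle. Then $P_uX$ has finite dimension, $L$ is invertible on it, and
\begin{equation}\label{dich}
\sum_{k\ge0}\big(\theta^{-k}\|L^kP_s\|+\theta^k\|L^{-k}P_u\|\big)<\infty.
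\end{equation}
The pairs $(\varphi_1,\nabla\varphi_2)$ with radial $\varphi_1,\varphi_2\in C_c^\infty(\RR^d)$ are dense in $X$. We can thus choose a finite-dimensional space $E$ of such pairs for which $P_u:E\to P_uX$ is an isomorphism. All the corresponding $\varphi_1,\varphi_2$ are supported in one ball $\{|x|\le\ell_0\}$. We enlarge $\ell_0$ so that $W>0$ on $[\ell_0,\infty)$.

\medskip
\noindent\textbf{Step 2: Orbits converging to the profile.} Write $\mathcal F(Z+v,\e)=Z+Lv+G(v,\e)$. Near the origin,
\begin{align*}
\|G(v,\e)\|_X&\le C(\|v\|_X^2+|\e|),\\
\|G(v,\e)-G(\tilde v,\e)\|_X&\le C(\|v\|_X+\|\tilde v\|_X+|\e|)\|v-\tilde v\|_X.
\end{align*}
Let $q\in X$ and $\e>0$ be small. We use the Lyapunov-Perron method in the space of sequences $v=(v_k)_{k\ge0}$ with norm $\|v\|_\theta=\sup_k\theta^{-k}\|v_k\|_X$. Given a small $v$, set $g_k=G(v_k,4^{-k}\e)$, and define $e\in E$ by
\[P_u(q+e)=-\sum_{j\ge0}L^{-1-j}P_ug_j.\]
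Then put
\[\Gamma(v)_k=L^kP_s(q+e)+\sum_{0\le j<k}L^{k-1-j}P_sg_j-\sum_{j\ge k}L^{k-1-j}P_ug_j.\]
By construction, $\Gamma(v)_0=q+e$ and $\Gamma(v)_{k+1}=L\Gamma(v)_k+g_k$. From \eqref{dich} and $\frac14<\theta<1$ we get
\begin{align*}
\|e\|_X+\|\Gamma(v)\|_\theta&\le C_3(\|q\|_X+\e+\|v\|_\theta^2),\\
\|\Gamma(v)-\Gamma(\tilde v)\|_\theta&\le C_3(\|v\|_\theta+\|\tilde v\|_\theta+\e)\|v-\tilde v\|_\theta.
\end{align*}
If $\eta=2C_3(\|q\|_X+\e)$ is small, $\Gamma$ is a contraction of the closed ball of radius $\eta$. Its fixed point gives a solution $z_k=Z+v_k$ of \eqref{iter} with
\[z_0=Z+q+e,\qquad\|e\|_X\le\eta,\qquad\|z_k-Z\|_X\le\eta\theta^k.\]
The solution $z=(n,w)$ of \eqref{KSe} starting from $z_0$ therefore exists on $[0,1)$. By Lemma \ref{lem-flow},
\[\sup_{0\le t\le3/4}\big\|D^kz(1-4^{-k}+4^{-k}t)-\bar z(t)\big\|_X\le C\theta^k.\]
In particular,
\begin{equation}\label{conv1}
\big\|(1-t)\,n\big(\sqrt{1-t}\,\cdot\,,t\big)-N\big\|_\infty\to0\qquad\text{as }t\nearrow1.
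\end{equation}

\medskip
\noindent\textbf{Step 3: The initial data.} Let $0\le\psi\le1$ be smooth, with $\psi=1$ on $[0,1]$ and $\psi=0$ on $[2,\infty)$. For $\ell>\ell_0$ take $q=(\psi(|x|/\ell)-1)Z$. This tends to zero in $X$ as $\ell\to\infty$. Writing $e=(\varphi_1,\nabla\varphi_2)$, we have $z_0=(\tilde n_0,\nabla\tilde c_0)$, where
\[\tilde n_0(x)=\psi(|x|/\ell)N(x)+\varphi_1(x),\qquad\tilde c_0(x)=\int_{|x|}^\infty\psi(r/\ell)W(r)\dd r+\varphi_2(x).\]
Both functions are radial, smooth and compactly supported, and both are nonnegative for $|x|\ge\ell_0$. On $\{|x|\le\ell_0\}$ we have $|\varphi_1|+|\varphi_2|\le C\eta$, and $N$ has a positive minimum. On the same ball the integral tends uniformly to $+\infty$ as $\ell\to\infty$, because $\tau rW\to2A>0$. We can therefore fix $\ell$ large and $T_0$ small such that Step 2 applies and $\tilde n_0,\tilde c_0\ge0$ for all $\e\in(0,T_0]$.

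Given $T\in(0,T_0]$, take $\e=T$ and
\[n_0(x)=T^{-1}\tilde n_0(x/\sqrt T),\qquad c_0(x)=\tilde c_0(x/\sqrt T).\]
By uniqueness, the rescaling which leads to \eqref{KSe} maps the solution of \eqref{KS} with these data to $z$. Proposition \ref{prop-local} and \eqref{conv1} now give $T_{\max}=T$ and \eqref{conv}.
\end{proof}

It remains to prove the upper bound for the critical damping. We use the function $n+\frac12|\nabla c|^2$ of \cite{Win10}, with a different coefficient. In place of the maximum principle we average against the backward heat kernel, as in \cite{GK85}.

\begin{proof}[Proof of Theorem \ref{thm-bound}]
Let $\alpha=\sqrt d-1\ge1$, and choose $\vartheta\in(\frac12,1)$ with $\alpha/\vartheta<\mu$. Constants may depend on the parameters and on the norms of the data.

\medskip
\noindent\textbf{Step 1: A subcritical estimate.} The function $y=n+\frac\alpha2|\nabla c|^2$ satisfies
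\[\partial_ty-\Delta y=(\alpha-1)\nabla n\cdot\nabla c-n\Delta c-\alpha|D^2c|^2-\alpha|\nabla c|^2+\la n-\mu n^2.\]
Fix $x_0\in\RR^d$ and $t_*>0$. For $0<t<\min\{t_*,T_{\max}\}$ write
\[s=t_*-t,\qquad\langle g\rangle=\big(e^{s\Delta}g(t)\big)(x_0),\qquad\mathcal Lc=\Delta c-\frac{x-x_0}{2s}\cdot\nabla c.\]
Then $\frac{\mathrm d}{\mathrm dt}\langle y\rangle=\langle\partial_ty-\Delta y\rangle$. Integration by parts against the Gaussian, together with $\nabla\mathcal Lc=\mathcal L\nabla c-\frac1{2s}\nabla c$, gives
\[\langle\nabla n\cdot\nabla c\rangle=-\langle n\mathcal Lc\rangle,\qquad
H:=\langle(\mathcal Lc)^2\rangle=\langle|D^2c|^2\rangle+\frac1{2s}\langle|\nabla c|^2\rangle.\]
Since $|\Delta c|\le\sqrt d\,|D^2c|$ and $\alpha-1+\sqrt d=2\alpha$,
\[\big\langle(\alpha-1)\nabla n\cdot\nabla c-n\Delta c\big\rangle\le2\alpha\langle n^2\rangle^{1/2}H^{1/2}\le\frac\alpha\vartheta\langle n^2\rangle+\vartheta\alpha H.\]
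We also have $(\la+1)n-(\mu-\alpha/\vartheta)n^2\le C$. Altogether,
\[\frac{\mathrm d}{\mathrm dt}\langle y\rangle\le\Big(\frac\vartheta s-1\Big)\langle y\rangle+C,\qquad\text{that is,}\qquad
\frac{\mathrm d}{\mathrm dt}\big(e^ts^\vartheta\langle y\rangle\big)\le Ce^ts^\vartheta.\]
Integrating in time, we find
\[s^\vartheta\langle y\rangle\le Ce^{-t}(t+s)^\vartheta+C\int_0^te^{-t'}(t'+s)^\vartheta\dd t'.\]
The right-hand side is bounded for $s\le1$. As $x_0$ and $t_*$ are arbitrary, and the heat semigroup is a contraction on $L^\infty$, we conclude that
\begin{equation}\label{Morrey}
\|e^{s\Delta}n(t)\|_\infty\le C(1+s^{-\vartheta})\qquad\text{for all }s>0,\ 0<t<T_{\max}.
\end{equation}

\medskip
\noindent\textbf{Step 2: Boundedness.} For $T<T_{\max}$ let $P=1+\sup_{t\le T}\|n(t)\|_\infty$. We use Duhamel's formula for $c$, the factorization $\nabla e^{s\Delta}=\nabla e^{s\Delta/2}e^{s\Delta/2}$, and \eqref{Morrey}. For $t\le T$ they give
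\[\|\nabla c(t)\|_\infty\le C+C\int_0^\infty e^{-s}s^{-1/2}\min\{P,1+s^{-\vartheta}\}\dd s\le CP^{1-\frac1{2\vartheta}}.\]
Now apply Duhamel's formula to $e^{-\la t}n$ on the interval $[(t-1/P)_+,t]$, and discard the term $-\mu n^2$. By \eqref{Morrey},
\[\|n(t)\|_\infty\le C\|n_0\|_\infty+CP^\vartheta+CP^{-1/2}\cdot P\cdot P^{1-\frac1{2\vartheta}}.\]
Thus $P\le C\big(P^\vartheta+P^{\frac32-\frac1{2\vartheta}}\big)$. Both exponents are less than one, so $P$ is bounded independently of $T$. Proposition \ref{prop-local} gives $T_{\max}=\infty$. The bound for $c$ follows from the estimate for $\nabla c$ above and from $\|c(t)\|_\infty\le\|c_0\|_\infty+P$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{CRS19} C. \textsc{Collot}, P. \textsc{Rapha\"el}, J. \textsc{Szeftel}, \emph{On the stability of type I blow up for the energy super critical heat equation}, Mem. Amer. Math. Soc. 260 (2019).
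\bibitem{CZ24} C. \textsc{Collot}, K. \textsc{Zhang}, \emph{On the stability of type I self-similar blowups for the Keller-Segel system in three dimensions and higher}, arXiv:2406.11358.
\bibitem{FLN82} D. G. \textsc{de Figueiredo}, P.-L. \textsc{Lions}, R. D. \textsc{Nussbaum}, \emph{A priori estimates and existence of positive solutions of semilinear elliptic equations}, J. Math. Pures Appl. 61 (1982), 41-63.
\bibitem{Fu21} M. \textsc{Fuest}, \emph{Approaching optimality in blow-up results for Keller-Segel systems with logistic-type dampening}, NoDEA Nonlinear Differential Equations Appl. 28 (2021), Paper No. 16.
\bibitem{GK85} Y. \textsc{Giga}, R. V. \textsc{Kohn}, \emph{Asymptotically self-similar blow-up of semilinear heat equations}, Comm. Pure Appl. Math. 38 (1985), 297-319.
\bibitem{GT} D. \textsc{Gilbarg}, N. S. \textsc{Trudinger}, Elliptic Partial Differential Equations of Second Order, Springer-Verlag, Berlin, 2001.
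\bibitem{GS24} I. \textsc{Glogi\'c}, B. \textsc{Sch\"orkhuber}, \emph{Stable singularity formation for the Keller-Segel system in three dimensions}, Arch. Ration. Mech. Anal. 248 (2024); arXiv:2209.11206.
\bibitem{HSZ23} Z. \textsc{Hassan}, W. \textsc{Shen}, Y. P. \textsc{Zhang}, \emph{Global existence of classical solutions of chemotaxis systems with logistic source and consumption or linear signal production on $\RR^n$}, arXiv:2310.16001.
\bibitem{Ji26} J. \textsc{Jiang}, \emph{An explicit logistic damping criterion for boundedness in a fully parabolic Keller-Segel system}, arXiv:2608.03869.
\bibitem{KaS16} K. \textsc{Kang}, A. \textsc{Stevens}, \emph{Blowup and global solutions in a chemotaxis-growth system}, Nonlinear Anal. 135 (2016), 57-72.
\bibitem{KS70} E. F. \textsc{Keller}, L. A. \textsc{Segel}, \emph{Initiation of slime mold aggregation viewed as an instability}, J. Theor. Biol. 26 (1970), 399-415.
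\bibitem{La15} J. \textsc{Lankeit}, \emph{Eventual smoothness and asymptotics in a three-dimensional chemotaxis system with logistic source}, J. Differential Equations 258 (2015), 1158-1191.
\bibitem{LZ24} Z. \textsc{Li}, T. \textsc{Zhou}, \emph{Finite-time blowup for Keller-Segel-Navier-Stokes system in three dimensions}, arXiv preprint (2024).
\bibitem{LWZ25} J. \textsc{Liu}, Y. \textsc{Wang}, T. \textsc{Zhou}, \emph{Finite time blowup for Keller-Segel equation with logistic damping in three dimensions}, arXiv:2504.12231.
\bibitem{Liu87} T.-P. \textsc{Liu}, \emph{Hyperbolic conservation laws with relaxation}, Comm. Math. Phys. 108 (1987), 153-175.
\bibitem{MP01} E. \textsc{Mitidieri}, S. I. \textsc{Pohozaev}, \emph{A priori estimates and blow-up of solutions to nonlinear partial differential equations and inequalities}, Proc. Steklov Inst. Math. 234 (2001), 1-362.
\bibitem{NZ22} Y. \textsc{Nie}, X. \textsc{Zheng}, \emph{Global-in-time boundedness of solution for Cauchy problem to the parabolic-parabolic Keller-Segel system with logistic growth}, arXiv:2201.01477.
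\bibitem{OT02} K. \textsc{Osaki}, T. \textsc{Tsujikawa}, A. \textsc{Yagi}, M. \textsc{Mimura}, \emph{Exponential attractor for a chemotaxis-growth system of equations}, Nonlinear Anal. 51 (2002), 119-144.
\bibitem{SS17} R. B. \textsc{Salako}, W. \textsc{Shen}, \emph{Global existence and asymptotic behavior of classical solutions to a parabolic-elliptic chemotaxis system with logistic source on $\RR^N$}, J. Differential Equations 262 (2017), 5635-5690.
\bibitem{TZK26} H. \textsc{Tang}, J. \textsc{Zheng}, Y. \textsc{Ke}, \emph{Eventual smoothness and sharp asymptotics in a four-dimensional Keller-Segel system with quadratic logistic degradation}, arXiv:2611.40676.
\bibitem{TW07} J. I. \textsc{Tello}, M. \textsc{Winkler}, \emph{A chemotaxis system with logistic source}, Comm. Partial Differential Equations 32 (2007), 849-877.
\bibitem{Win10} M. \textsc{Winkler}, \emph{Boundedness in the higher-dimensional parabolic-parabolic chemotaxis system with logistic source}, Comm. Partial Differential Equations 35 (2010), 1516-1537.
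\bibitem{Win13} M. \textsc{Winkler}, \emph{Finite-time blow-up in the higher-dimensional parabolic-parabolic Keller-Segel system}, J. Math. Pures Appl. 100 (2013), 748-767.
\bibitem{Win17} M. \textsc{Winkler}, \emph{Emergence of large population densities despite logistic growth restrictions in fully parabolic chemotaxis systems}, Discrete Contin. Dyn. Syst. Ser. B 22 (2017), 2777-2793.
\bibitem{Xiang18} T. \textsc{Xiang}, \emph{How strong a logistic damping can prevent blow-up for the minimal Keller-Segel chemotaxis system?}, J. Math. Anal. Appl. 459 (2018), 1172-1200.
\bibitem{ZLBZ18} J. \textsc{Zheng}, Y. \textsc{Li}, G. \textsc{Bao}, X. \textsc{Zou}, \emph{A new result for global existence and boundedness of solutions to a parabolic-parabolic Keller-Segel system with logistic source}, J. Math. Anal. Appl. 462 (2018), 1-25.
\end{thebibliography}
\end{document}
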